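\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Solubility of varieties in extensions of number fields}
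\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every number field $K$ and every additive semigroup $\Sigma$ of positive integers, there is a smooth projective geometrically unirational variety over $K$ which has a point over a finite extension $L$ precisely when $[L:K]\in\Sigma$. As an application, we disprove a conjecture of Mazur and Rubin: the algebraic points of a variety with a single $K$-rational point can generate every finite extension of $K$. We also determine all the sets of degrees which occur in this way for smooth projective geometrically integral varieties.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fields generated by points}
Let $K$ be a number field and $V$ an irreducible variety over $K$. In their work on diophantine stability, B. Mazur and K. Rubin \cite[\S1.2]{MR} study the set of fields
\[\CL(V;K)=\{K(x): x\in V(\ov K)\}.\]
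If $V$ contains a curve which is $K$-isomorphic to an open subset of $\PP^1$, then every finite extension of $K$ lies in $\CL(V;K)$. They conjecture the converse, and they prove it for curves \cite[Theorem 1.8]{MR}.

We call a variety \emph{nice} if it is smooth, projective and geometrically integral. A variety with finitely many $K$-points contains no nonempty open subset of $\PP^1_K$. So the following theorem disproves the conjecture over every number field.

\begin{thm}\label{Main}
There is a nice variety $V$ over $K$ with exactly one $K$-rational point such that $\CL(V;K)$ consists of all finite extensions of $K$.
\end{thm}

\begin{proof}
Theorem \ref{main} below, with $\Sigma=\{2,3,4,\dots\}$, gives a nice variety $X$ such that $\CL(X;K)$ consists of all finite extensions other than $K$. Put $Z=X\sqcup\Spec K$. By Proposition \ref{embed}, $Z$ is a closed subscheme of a nice variety $V$ with $V(K)=Z(K)$.
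\end{proof}

The essential point is thus to find a variety which has points over every finite extension of $K$ except $K$ itself. For $K=\Q$ we write down equations in \S\ref{explicit}. This is one case of a general result on solubility in extensions, which we now state.

\subsection{Solubility in extensions of prescribed degrees}

\begin{defn}
A variety $X$ over $K$ realizes a set $\Sigma$ of positive integers if, for every finite extension $L/K$,
\[X(L)\neq\emptyset\iff [L:K]\in\Sigma.\]
\end{defn}

\begin{thm}\label{main}
Let $\Sigma$ be a nonempty set of positive integers which is closed under addition. Then $\Sigma$ is realized by a nice, geometrically unirational variety $X$ over $K$, and moreover
\[\CL(X;K)=\{L: [L:K]\in\Sigma\}.\]
\end{thm}

Varieties with no rational point but with points of many degrees have long been known (see e.g. \cite{BLM}), and the set of degrees of closed points is studied in \cite{CMP,CV2}. Such results provide a point over \emph{some} field of a given degree, whereas Theorem \ref{main} provides one over \emph{every} field of that degree. Without the condition of unirationality, we can describe all the realizable sets.

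\begin{thm}\label{classification}
A nonempty set $\Sigma$ of positive integers is realized by a nice variety over $K$ if and only if it contains all positive multiples of each of its elements and all sufficiently large multiples of $\gcd\Sigma$.
\end{thm}

\subsection{Existential sentences}
For each $n>1$, P. Dittmann \cite[\S4]{Dit} constructs an existential sentence which is false in $K$ and true in every extension of $K$ of degree $n$. This seems to be the earlier result closest to ours. His sentence grows with $n$, and the proof uses the classification of finite simple groups. The case $n=2$ of the following corollary gives one sentence for all proper extensions.

\begin{coro}
For every $n\geq1$ there is an existential sentence in the language of rings, with parameters in $K$, which holds in an algebraic extension $L/K$ if and only if $[L:K]\geq n$.
\end{coro}
\begin{proof}
Let $X$ realize $\{n,n+1,\dots\}$, and take the sentence saying that $X$ has a point. It also holds in infinite algebraic extensions, since these contain finite extensions of degree at least $n$.
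\end{proof}

Diophantine definitions of $\Z$, such as the recent one over $\Q$ of Bhargava and Burungale \cite{BB}, do not supply this kind of uniformity. Indeed an existential formula defining $\Z$ in all number fields would define $\Z$ in $\ov\Q$, contrary to quantifier elimination.

\subsection{Some general remarks}
Our varieties fail to have points because of a Brauer--Manin obstruction. For the behavior of this obstruction under field extensions, see \cite{CV1,RV,Vir}. The next proposition shows that neither local conditions nor classes in $\Br_1X=\ker(\Br X\to\Br X_{\ov K})$ can account for the case $\Sigma=\{2,3,\dots\}$.

\begin{prop}\label{persistence}
Let $X$ be a nice variety over $K$ with no adelic point orthogonal to $\Br_1X$. Then $X(L)=\emptyset$ for finite extensions $L/K$ of arbitrarily large degree.
\end{prop}

We therefore use transcendental classes. The construction has two steps. In Sections \ref{symbols} and \ref{global} we build a variety with a Brauer class $\alpha$ whose values on $L$-points, for every $L$ at once, are exactly the $M$-torsion classes of $\Br L$ which split away from a fixed place $v$ of $K$. In Sections \ref{local} and \ref{degrees} we restrict the invariants of $\alpha$ above $v$. Over a small extension of $K_v$ of degree $m$, the invariant must be a sum of $m$ elements of a given finite set $I\subset\Q/\Z$, and over all other extensions it is free. The reciprocity law then turns solubility into a question about zero sums in $I$.

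Several of the tools have a history. Making a symbol unramified on a family of splitting varieties is the idea behind the examples of Artin--Mumford \cite{AM}, Colliot-Th\'el\`ene--Ojanguren \cite{CTO} and Hassett--Pirutka--Tschinkel \cite{HPT}. Transcendental obstructions to the Hasse principle go back to Harari \cite{Har}. Diophantine conditions on the ramification of varying quaternion algebras appear in the work of Poonen \cite{Poo09}, Koenigsmann \cite{Koe} and Daans \cite{Daa}. Evaluation maps with prescribed image over the ground field are constructed in \cite{BPP}. The polynomial of Lemma \ref{kochen} is a variant of Kochen's operator \cite{Koc}, which is combined with central simple algebras in \cite{ADF}.

The variety of Theorem \ref{Main} has large dimension, and it contains rational curves over $\ov K$. We do not determine the least dimension of a counterexample, nor whether there is one with no rational curve over $\ov K$. Theorem \ref{classification} and Proposition \ref{persistence} are proved in Section \ref{supp}.

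\section{Examples and applications}

\subsection{Equations soluble in every number field except $\Q$}\label{explicit}
This example shows the method in its simplest form. It uses Lemmas \ref{power}, \ref{standard} and \ref{approx} with $K=\Q$, $M=2$, $v=3$ and $c=2^9/3^2$. Put
\begin{align*}
d(a,b)&=1+\frac{512\,ab}{9(1-a-b)^3},\\
h(a,b)&=R(R+27),\quad\text{where } R=(a-3)^2+9(b+1)^2,\\
f(u)&=1+\tfrac1{15}(u^3-u)^2+(u^3-u)^4.
\end{align*}
Consider the three equations in fourteen unknowns
\begin{equation}\label{system}
\left\{\begin{aligned}
a_ix_i^2+b_iy_i^2-a_ib_iz_i^2&=d(a_i,b_i),\qquad i=1,2,\\
2x_3^2+15y_3^2-30z_3^2&=h(a_1,b_1)\,h(a_2,b_2)\,f(u),
\end{aligned}\right.
\end{equation}
where $a_i$, $b_i$, $1-a_i-b_i$ and the three right-hand sides are required to be nonzero.

\begin{prop}
The system \eqref{system} has a solution in a number field $L$ if and only if $L\neq\Q$.
\end{prop}
\begin{proof}
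For nonzero $a,b,g$ in a field $F$ of characteristic zero, $ax^2+by^2-abz^2=g$ is soluble if and only if the quaternion algebra $(a,b)$ splits over $F[T]/(T^2-g)$. The algebra $(2,15)$ over $\Q$ ramifies exactly at $3$ and $5$. We need two local facts.

(a) If $a,b\in\Q_3$ and $h(a,b)$ is a nonsquare, then $(a,b)$ is nonsplit over $\Q_3$. Indeed we must have $\ord_3R\geq3$. Since $\ord_3R=2\min(\ord_3(a-3),1+\ord_3(b+1))$, this forces $a\equiv3\bmod 9$ and $b\equiv-1\bmod3$.

(b) All values of $f$ on $\Q_3$ are nonzero squares, because the first term dominates for $u\in\Z_3$ and the last one otherwise. If $E$ has odd degree $>1$ over $\Q_3$, or odd degree over $\Q_5$, then $f$ takes a value of odd order on $E$. Indeed, choose $u$ with $u^3-u$ a unit if the residue field has more than three elements, and a uniformizer otherwise. The middle term then dominates and has odd order.

Suppose there is a solution in $\Q$. By Lemma \ref{power}, the first two equations force $(a_i,b_i)$ to split at all places other than $3$. By reciprocity these algebras also split at $3$. By (a) and (b), the last right-hand side is a square in $\Q_3$. Then $(2,15)$ splits over $\Q_3$, a contradiction.

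Now let $L\neq\Q$. Choose $\varepsilon_w\in(\frac12\Z/\Z)^2$ for $w\mid3$, with sum zero, such that $\varepsilon_w\neq0$ whenever $L_w=\Q_3$. This is clearly possible if some $L_w\neq\Q_3$. Otherwise there are at least two places above $3$, and zero is a sum of two, and also of three, nonzero vectors.

At each $w\mid 3$, Lemma \ref{standard} gives two standard points with $h\neq0$ whose invariants form the vector $\varepsilon_w$. When $L_w=\Q_3$ we take one of the pairs
\[((3,2),(3,1)),\qquad((3,1),(3,2)),\qquad((3,2),(6,2)).\]
As $h(3,2)=4\cdot3^7$, $h(3,1)=28\cdot3^4$ and $h(6,2)=130\cdot3^4$, the product of the two values of $h$ is then a nonsquare. By Lemma \ref{approx} we can approximate these local points by $(a_1,b_1),(a_2,b_2)\in L^2$ for which the first two equations are soluble. By (b), $f(0)=1$ and weak approximation, there is $u\in L$ such that the last right-hand side is nonzero and is a nonsquare at every place of odd local degree above $3$ or $5$. Adjoining its square root splits $(2,15)$, so the last equation is soluble too.
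\end{proof}

\subsection{Finitely many exceptional fields}
A variety with no point over a field has none over its subfields. For a finite set of fields, this is the only constraint.

\begin{coro}
Let $K_1,\dots,K_r$ be finite extensions of $K$. There is a nice, geometrically unirational variety $X$ over $K$ such that, for $L/K$ finite, $X(L)=\emptyset$ if and only if $L$ embeds over $K$ into some $K_i$.
\end{coro}
\begin{proof}
Let $X_i$ be given by Theorem \ref{main} over $K_i$ for $\Sigma=\{2,3,\dots\}$, and put $X=\prod_i\Res_{K_i/K}X_i$. Then $X(L)=\prod_iX_i(L\otimes_KK_i)$. This set is empty exactly when, for some $i$, the $K_i$-algebra $L\otimes_KK_i$ has $K_i$ as a factor.
\end{proof}

\section{Symbols and splitting varieties}\label{symbols}

All fields have characteristic zero. We use the following standard facts, for which we refer to \cite{CTS}. For local fields, restriction multiplies the invariant $\inv:\Br E\hookrightarrow\Q/\Z$ by the degree, and corestriction preserves it. For a number field $L$ the sequence
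\begin{equation}\label{reciprocity}
0\to\Br L\to\bigoplus_w\Br L_w\xrightarrow{\sum\inv_w}\Q/\Z\to0
\end{equation}
is exact. If $X$ is smooth and geometrically integral over a local field $E$, then evaluation of a Brauer class on $X(E)$ is locally constant, and the $E$-points of any dense open subvariety are dense in $X(E)$. On a smooth quasi-projective variety, every Brauer class is represented by an Azumaya algebra (Gabber). A class over its function field which is unramified at all prime divisors extends to the variety (purity).

We write $\ord$ for the normalized valuation of a discretely valued field. Given a morphism $Y\to U$, a point $P\in U(F)$ \emph{lifts} to $Y$ if it is the image of a point of $Y(F)$.

\subsection{Splitting varieties}
Let $U$ be a smooth, geometrically integral, quasi-projective variety. Let $\beta\in\Br U$, $g\in\CO(U)^\times$ and $m\geq1$. Let $W\to U$ be the finite \'etale cover $T^m=g$. Choose a Severi--Brauer scheme $B\to U$ of class $\beta$ and put
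\[\CS(\beta;m,g)=\Res_{W/U}(B\times_UW).\]
This is smooth and projective over $U$, and its geometric fibres are products of projective spaces. A point $P\in U(F)$ lifts to it if and only if $\beta(P)$ splits over the \'etale algebra $F[T]/(T^m-g(P))$. In particular $P$ lifts if $\beta(P)=0$, and the following hold.
\begin{itemize}
\item[({\bf S1})] If $P$ lifts and $g(P)\in F^{\times m}$, then $\beta(P)=0$.
\item[({\bf S2})] If $F$ is a nonarchimedean local field, $m\beta(P)=0$ and $\ord g(P)$ is prime to $m$, then $P$ lifts.
\item[({\bf S3})] If $F$ is a number field and $P$ lifts over every completion of $F$, then $P$ lifts.
\end{itemize}
Indeed, the algebra has $F$ as a factor in ({\bf S1}), it is a field of degree $m$ in ({\bf S2}), and ({\bf S3}) follows from \eqref{reciprocity} for its factors.

\subsection{A function attached to a symbol}
Let $M$ be an even positive integer. Over a field with a chosen primitive $M$-th root of unity, let $(a,b)_M$ be the class of the symbol algebra of degree $M$. It is bilinear, killed by $M$, and satisfies $(a,1-a)_M=0$. For a constant $c$, put
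\[s=1-a-b,\qquad d=1+\frac{c\,ab}{s^3}.\]

\begin{lem}\label{power}
Let $F$ be a field containing $\mu_M$, and let $a,b,c\in F$ with $abs\neq0$. Then $d\in F^{\times M}$ in each of the following cases.
\begin{itemize}
\item[(1)] $F$ is a nonarchimedean local field, $c\in M^9\CO_F$ and $(a,b)_M\neq0$.
\item[(2)] $F$ is complete and discretely valued of residue characteristic zero, $c\in\CO_F$ and $(a,b)_M$ is ramified.
\item[(3)] $F=\R$, $c>0$ and $(a,b)_M\neq0$.
\end{itemize}
\end{lem}
\begin{proof}
In case (3) we have $M=2$ and $a,b<0$, so $d>1$.

In cases (1) and (2), Hensel's lemma gives $1+y\in F^{\times M}$ whenever $|y|<|M|^2$. Put $\rho=\max(1,|a|,|b|)$, and suppose $|s|<|M|^2\rho$. If $\rho=1$, then $a+b=1-s=z^M$ for some $z\in F^\times$, and $(a,b)_M=(a/z^M,b/z^M)_M=0$. If $\rho=|a|$, then $1-b=a+s\in aF^{\times M}$, and $(a,b)_M=(1-b,b)_M=0$. The case $\rho=|b|$ is symmetric. Each contradicts the hypothesis. Hence $|s|\geq|M|^2\rho$ and
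\[|d-1|\leq|M|^3\,|ab|/\rho^3.\]
Here $|ab|\leq\rho^3$, with equality only when $a$ and $b$ are both units. If $|M|<1$, we get $|d-1|<|M|^2$. If $|M|=1$, a symbol of two units is unramified, and is zero in case (1). So $a,b$ are not both units, and $|d-1|<1=|M|^2$.
\end{proof}

\subsection{Standard points}\label{setup}
Put $K'=K(\mu_M)$ and fix a primitive $M$-th root of unity in it. Fix a finite place $v\nmid M$ of $K$ which splits completely in $K'$. Let $\kappa\in K$ generate a positive power of the prime ideal of $v$, and take
\[c=M^9\kappa^{-M}.\]
In every finite extension of $K$, the element $c$ is positive at the real places and lies in $M^9\CO_w$ at the finite places $w\nmid v$. At the places above $v$, its order is a negative multiple of $M$.

Let $U'\subset\A^2_{K'}$ be the open subset where $a,b,s,d$ are nonzero. Put
\[\alpha'=(a,b)_M\in\Br U',\qquad H=\CS(\alpha';M,d)\longrightarrow U'.\]

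\begin{defn}
Let $E$ be a finite extension of a completion of $K'$ above $v$. A point $(a,b)\in U'(E)$ is standard if $a$ is a uniformizer and $b$ is a unit.
\end{defn}

\begin{lem}\label{standard}
For every $x\in\frac1M\Z/\Z$, the standard points with $\inv\alpha'=x$ form a nonempty open subset of $E^2$. Every standard point lifts to $H$.
\end{lem}
\begin{proof}
For a uniformizer $a$, the extension $E(a^{1/M})/E$ is cyclic and totally ramified of degree $M$. So $b\mapsto(a,b)_M$ maps $\CO_E^\times$ onto $(\Br E)[M]$. The pairs of a uniformizer and a unit with invariant $x$ therefore form a nonempty open subset of $E^2$, and this subset meets $U'(E)$.

Let $(a,b)$ be standard. If $(a,b)_M=0$, it lifts. Otherwise $b$ is not a principal unit, since principal units are $M$-th powers. Then $s$ is a unit and $\ord d=1+\ord c\equiv1\bmod M$, so ({\bf S2}) applies.
\end{proof}

\section{Passage to global points}\label{global}

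We keep the notation of \S\ref{setup}.

\subsection{Over fields containing $\mu_M$}
\begin{lem}\label{approx}
Let $L'/K'$ be a finite extension. For each place $w$ of $L'$ above $v$, let $P_w\in U'(L'_w)$ be standard, and suppose $\sum_{w\mid v}\inv_w\alpha'(P_w)=0$. Then there are points of $U'(L')$ which lift to $H$ and are arbitrarily close to all the $P_w$.
\end{lem}
\begin{proof}
Write $P_w=(a_w,b_w)$. By \eqref{reciprocity} there is $\beta\in(\Br L')[M]$ equal to $\alpha'(P_w)$ at each $w\mid v$ and zero elsewhere. Choose $a\in L'$ close to all the $a_w$. The cyclic extension $F=L'(a^{1/M})$ has local degree $M$ at every $w\mid v$, so it splits $\beta$. Hence $\beta=(a,b_0)_M$ for some $b_0\in L'^\times$.

Over $L'_w$ we have $(a,b_w)_M=(a_w,b_w)_M=(a,b_0)_M$, so $b_w/b_0$ is a norm from $F\otimes_{L'} L'_w$. By weak approximation in $F$, there is $y\in F^\times$ such that $b=b_0\mathrm{N}_{F/L'}(y)$ is close to all the $b_w$. The point $P=(a,b)$ is then standard at each $w\mid v$, and $\alpha'(P)=\beta$. It lifts locally above $v$ by Lemma \ref{standard}, and elsewhere because $\beta$ is locally zero. We conclude by ({\bf S3}).
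\end{proof}

Choose a nice compactification $\ov H$ of $H$ over $K'$.

\begin{lem}\label{unramified}
The class $\alpha'$ extends to $\Br\ov H$. It vanishes on $\ov H(E)$ whenever $E$ is a finite extension of a completion of $K'$ at a place not above $v$.
\end{lem}
\begin{proof}
Let $F$ be the completion of the function field of $\ov H$ at a prime divisor. The generic point gives a point of $H(F)$. If $\alpha'$ were ramified over $F$, Lemma \ref{power}(2) and ({\bf S1}) would show that it is zero over $F$, which is absurd. So $\alpha'$ extends by purity.

In the same way, Lemma \ref{power}(1),(3) and ({\bf S1}) show that $\alpha'$ vanishes on $H(E)$. By density and local constancy it vanishes on $\ov H(E)$.
\end{proof}

\subsection{Over arbitrary extensions of $K$}
Put
\[U=\Res_{K'/K}U',\qquad G^\circ=\Res_{K'/K}H,\qquad G=\Res_{K'/K}\ov H.\]
Then $U$ is open in $\A^r_K$ with $r=2[K':K]$, the variety $G$ is a nice compactification of $G^\circ$, and $G^\circ$ maps to $U$. Pull $\alpha'$ back along the canonical map $G_{K'}\to\ov H$ and let $\alpha\in(\Br G)[M]$ be its corestriction. For a field $F\supset K$ and $x\in G(F)=\ov H(F\otimes_KK')$, we have
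\[\alpha(x)=\Cor_{F\otimes_KK'/F}\,\alpha'(x).\]
The same formula defines a class on $U$, also written $\alpha$. The two classes agree on $G^\circ$.

Let $S_v$ be the set of places of $K'$ above $v$. Since $v$ splits completely, for a finite extension $E/K_v$ we have $U(E)=\prod_{v'\in S_v}U'(E)$, where $K'$ embeds in $E$ through $v'$ in the corresponding factor. We call $P=(P_{v'})\in U(E)$ \emph{standard} if all the $P_{v'}$ are standard. Its \emph{type} is the function
\[t:S_v\to\tfrac1M\Z/\Z,\qquad t(v')=\inv\alpha'(P_{v'}).\]
Writing $|t|=\sum_{v'}t(v')$, we have $\inv\alpha(P)=|t|$. By Lemma \ref{standard}, the standard points of any given type form a nonempty open subset of $E^r$.

\begin{prop}\label{gadget}
Let $L/K$ be a finite extension.
\begin{itemize}
\item[(1)] The class $\alpha$ vanishes on $G(L_w)$ for every place $w\nmid v$.
\item[(2)] Let $x_w\in\frac1M\Z/\Z$, for $w\mid v$, have sum zero. There are types $t_w$ with $|t_w|=x_w$ such that any family of standard points $P_w\in U(L_w)$ of types $t_w$ can be approximated by points of $U(L)$ which lift to $G^\circ$.
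\item[(3)] The set $\alpha(G(L))$ consists of all classes in $(\Br L)[M]$ which split at every $w\nmid v$.
\item[(4)] The variety $G_{\ov K}$ is dominated by a rational variety over whose function field $\alpha$ vanishes.
\end{itemize}
\end{prop}
\begin{proof}
Assertion (1) follows from Lemma \ref{unramified}.

For (2), write $L\otimes_KK'=\prod_jL_j$ as a product of fields. The places above $v$ of all the $L_j$ together correspond to the pairs $(w,v')$, and the completion at $(w,v')$ is $L_w$. Each $w$ extends to a place $(w,v'_w)$ of $L_1$. Let $t_w$ take the value $x_w$ at $v'_w$ and zero elsewhere. For each $j$, the prescribed invariants at the places of $L_j$ then have sum zero. Since $U(L)=\prod_jU'(L_j)$, it remains to apply Lemma \ref{approx} to each $L_j$.

Assertion (3) follows from (1), (2) and \eqref{reciprocity}.

For (4), pull $H$ back along the substitution $a=a_0^M$. The symbol becomes trivial, so the generic fibre over the $(a_0,b)$-plane is a Weil restriction of a projective space. The resulting variety is therefore rational. Finally, $G_{\ov K}$ is the product of the conjugates of $\ov H$, and on it $\alpha$ is the sum of the conjugates of $\alpha'$.
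\end{proof}

\section{Local conditions in all extensions}\label{local}

We keep $M$, $v$, $U$ and $\alpha$. Fix an integer $N\geq1$ and a nonempty subset $I\subset\frac1M\Z/\Z$. For $m\geq1$, let $mI$ denote the set of sums of $m$ elements of $I$, with repetitions allowed.

\begin{defn}
A finite extension of $K_v$ is small if its ramification index is at most $N$ and its residue degree divides $N!$.
\end{defn}

There are finitely many small fields in $\ov{K_v}$, and every extension of degree at most $N$ is small. We also write $v$ for the valuation on $\ov{K_v}$ with $v(K_v^\times)=\Z$. Let $q$ be the cardinality of the residue field of $v$, and put
\[Q=q^{N!},\qquad\wp(u)=u^Q-u.\]
Choose a prime $\ell>N$ with $v\nmid\ell$. The degree of a small field is prime to $\ell$, and its principal units are $\ell$-th powers. Choose a finite place $v_0\neq v$ of $K$ at which $\wp(2)$ is a unit, and let $\pi\in K$ be a uniformizer at both $v$ and $v_0$.

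\subsection{Detecting the fields which are not small}
\begin{lem}\label{kochen}
There is $\varphi\in K[u]$ with $\varphi(0)=1$ and the following properties.
\begin{itemize}
\item[(1)] If $E/K_v$ is small, then $\varphi(E)\subset E^{\times\ell}$.
\item[(2)] Let $E$ be an extension of $K_v$ which is not small, or any extension of $K_{v_0}$, of finite degree prime to $\ell$. Then $\varphi$ takes on $E$ a nonzero value whose order is prime to $\ell$.
\end{itemize}
\end{lem}
\begin{proof}
Put $A=\ell N(N+1)$ and $B=\ell N+1$, so that $A/(N+1)<B<A/N$. Define
\[\varphi=1+\pi^{-B}\wp^A+\wp^{2A}.\]

Let $E$ be small. If $u\in\CO_E$, then $v(\wp(u))\geq1/N$, since the residue field is contained in $\mathbb F_Q$. So $\varphi(u)$ is a principal unit. If $u\notin\CO_E$, then $v(\wp(u))\leq-1/N$, and $\varphi(u)/\wp(u)^{2A}$ is a principal unit. This proves (1).

Suppose $E/K_v$ is not small. There is $u\in E$ with $0\leq v(\wp(u))\leq1/(N+1)$. Indeed, if the residue degree does not divide $N!$, take a unit whose residue is outside $\mathbb F_Q$. Otherwise take a uniformizer. If instead $E$ is an extension of $K_{v_0}$, take $u=2$. In all cases the middle term of $\varphi(u)$ has negative valuation and the other two are integral. Hence
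\[\ord\varphi(u)=A\ord\wp(u)-B\ord\pi\equiv-\ord\pi\pmod\ell.\]
As $\ord\pi$ is the ramification index of $E$, this proves (2).
\end{proof}

\subsection{Prescribing the invariants over small fields}
\begin{lem}\label{bump}
There is a nonzero polynomial $\psi$ on $\A^r_K$ with the following properties, for every small field $E$.
\begin{itemize}
\item[(1)] For every type $t$ with $|t|\in[E:K_v]I$, there is a standard point $P_{E,t}\in U(E)$ of type $t$ at which $\psi$ is nonzero and has order prime to $\ell$.
\item[(2)] If $P\in U(E)$ and $\psi(P)\notin E^{\times\ell}$, then $\inv\alpha(P)\in[E:K_v]I$.
\end{itemize}
\end{lem}
\begin{proof}
For each small $E\subset\ov{K_v}$, Krasner's lemma gives a finite extension $F_E/K$ inside $E$ with $F_E\otimes_KK_v=E$. For each $t$ as in (1), the standard points of type $t$ whose first coordinate generates $E$ over $K_v$ form a nonempty open subset of $E^r$. Choose $P_{E,t}$ in this subset with coordinates in $F_E$. It defines a closed point of $U$ with residue field $F_E$, whose $\ov{K_v}$-points are exactly the $K_v$-conjugates of $P_{E,t}$. Let $Z$ be the union of these finitely many closed points.

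Let $E$ be small and $z\in Z(E)$. Then $z$ is conjugate over $K_v$ to some $P_{E_0,t}$, and $K_v(z)\cong E_0$. So the invariant of $\alpha(z)$ over $E$ is
\[[E:K_v(z)]\cdot|t|\in[E:K_v]I.\]
By local constancy, $Z(E)$ has an open neighborhood $\Omega_E\subset U(E)$ on which $\inv\alpha$ takes values in $[E:K_v]I$.

Choose polynomials $f_0,\dots,f_{m-1}$ over $K$ whose common zero set in $\A^r$ is $Z$. Since $Z$ is finite, we may include, for each coordinate, a nonconstant polynomial in that coordinate alone. Put
\[R=\sum_{i=0}^{m-1}\pi^if_i^{\,m\cdot N!}.\]
At a point of $E^r$ with $E$ small, the nonzero terms have integral valuations which are distinct modulo $m$. So $v(R)$ is the minimum of their valuations. The sets $\{P\in E^r:v(R(P))\geq j\}$ are therefore compact, and they decrease to $Z(E)$ as $j\to\infty$. Fix an integer $j$ so large that this set lies in $\Omega_E$ for each of the finitely many small $E$. Define
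\[\psi=(R+\pi^j)^{\ell-1}(R+\pi^{j+1}).\]
Then $\psi(P_{E,t})=\pi^{j\ell+1}$, which gives (1). If $P\notin\Omega_E$, then $v(R(P))<j$, and $\psi(P)$ is $R(P)^\ell$ times a principal unit. This gives (2).
\end{proof}

\section{The degrees of global points}\label{degrees}

\begin{prop}\label{sums}
Let $M$ be even, $N\geq1$, and $I\subset\frac1M\Z/\Z$ nonempty. There is a nice, geometrically unirational variety $Y$ over $K$ such that the following hold for every extension $L/K$ of finite degree $n$.
\begin{itemize}
\item[(1)] If $n\leq N$ and $Y(L)\neq\emptyset$, then $0\in nI$.
\item[(2)] If $0\in nI$, then $L\in\CL(Y;K)$.
\end{itemize}
\end{prop}
\begin{proof}
We use the objects of Sections \ref{global} and \ref{local}. Let $D\in\Br K$ have invariant $1/\ell$ at $v$, invariant $-1/\ell$ at $v_0$, and invariant zero elsewhere. Form $\CS(D;\ell,\psi\varphi)$ over the open subset of $U\times\A^1$ where $\psi(P)\varphi(u)\neq0$, and put
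\[Y^\circ=G^\circ\times_U\CS(D;\ell,\psi\varphi).\]
This variety is smooth, quasi-projective and geometrically integral. By resolution of singularities it has a nice compactification $Y$ such that $Y^\circ\to G^\circ$ extends to $Y\to G$. We pull $\alpha$ back to $Y$. Since $D$ splits over $\ov K$, the variety $Y_{\ov K}$ is birational to the product of $G_{\ov K}$ with an affine space. It is unirational by Proposition \ref{gadget}(4).

For a place $w$ of $L$, write $n_w$ for its local degree over $K$.

(1) Let $y\in Y(L)$ and $w\mid v$. Choose a point of $Y^\circ(L_w)$ so close to $y$ that $\alpha$ has the same value on it, and let $(P,u)$ be its image in $U\times\A^1$. As $n\leq N$, the field $L_w$ is small, so it does not split $D$. By ({\bf S1}), $\psi(P)\varphi(u)$ is not an $\ell$-th power. By Lemma \ref{kochen}(1), neither is $\psi(P)$. Lemma \ref{bump}(2) now gives
\[\inv_w\alpha(y)\in n_wI.\]
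The invariants at $w\nmid v$ vanish by Proposition \ref{gadget}(1). Since $\sum_{w\mid v}n_w=n$, reciprocity yields $0\in nI$.

(2) Divide $n$ elements of $I$ with sum zero into groups of sizes $n_w$, for $w\mid v$. This gives $x_w\in n_wI$ with $\sum_{w\mid v}x_w=0$. Let $t_w$ be the types provided by Proposition \ref{gadget}(2). If $L_w$ is small, take $P_w=P_{L_w,t_w}$ from Lemma \ref{bump}(1). Otherwise take any standard point $P_w$ of type $t_w$ with $\psi(P_w)\neq0$. Approximating these points, we obtain $P\in U(L)$ which lifts to $G^\circ$, such that $\psi(P)\neq0$ and $\ord_w\psi(P)$ is prime to $\ell$ at each $w\mid v$ with $L_w$ small.

Next we choose $u_w\in L_w$ for each $w$ above $v$ or $v_0$. If $\ell\mid n_w$ or $\ell\nmid\ord_w\psi(P)$, take $u_w=0$. At any remaining place Lemma \ref{kochen}(2) applies, and we take $u_w$ with $\ord_w\varphi(u_w)$ prime to $\ell$. Choose $u\in L$ close to all the $u_w$. We may require $K(u)=L$, because the finitely many proper subextensions of $L/K$ span proper subspaces of $L\otimes_KK_v$.

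Now $\psi(P)\varphi(u)$ is nonzero, and its order is prime to $\ell$ at every place where $D_L$ is nonsplit. By ({\bf S2}) and ({\bf S3}), the point $(P,u)$ lifts to $\CS(D;\ell,\psi\varphi)$. We obtain a point of $Y^\circ(L)$, and it generates $L$ because $u$ does.
\end{proof}

Proposition \ref{sums} excludes only finitely many degrees. The others are excluded by a divisibility condition.

\begin{prop}\label{divisibility}
For every $\delta\geq1$, the set of positive multiples of $\delta$ is realized by a nice, geometrically unirational variety $X_\delta$ over $K$.
\end{prop}
\begin{proof}
Take $M=2\delta$. Carry out the construction of Section \ref{global} for two different places $v_1,v_2$ as in \S\ref{setup}, obtaining $(G_1,\alpha_1)$ and $(G_2,\alpha_2)$. Let $D\in\Br K$ have invariant $1/\delta$ at $v_1$, invariant $-1/\delta$ at $v_2$, and invariant zero elsewhere. Let $X_\delta\to G_1\times G_2$ be a Severi--Brauer scheme of class $\alpha_1+\alpha_2-D$. It is nice, and it is geometrically unirational by Proposition \ref{gadget}(4).

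By Proposition \ref{gadget}(3), $X_\delta(L)\neq\emptyset$ if and only if $D_L=\beta_1+\beta_2$, where $\beta_i\in(\Br L)[M]$ splits away from $v_i$. By \eqref{reciprocity}, such a decomposition exists exactly when
\[\sum_{w\mid v_1}\inv_wD_L=\frac{[L:K]}{\delta}\]
vanishes in $\Q/\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\delta=\gcd\Sigma$. The semigroup $\Sigma$ contains all large multiples of $\delta$ and has a finite set of generators $n_1,\dots,n_k$. Choose $N\geq\max_in_i$ such that every multiple of $\delta$ exceeding $N$ lies in $\Sigma$. Put $\lambda=N^2+1$ and
\[J=\{\lambda^i,\ -(n_i-1)\lambda^i:1\leq i\leq k\}\subset\Z.\]
Let $M$ be an even integer greater than $N\max_{x\in J}|x|$, and let $I$ be the image of $\frac1MJ$ in $\Q/\Z$. The sums of $n$ elements of $J$ are the integers
\begin{equation}\label{zero-sum}
\sum_{i=1}^k\bigl(p_i-(n_i-1)q_i\bigr)\lambda^i,\qquad p_i,q_i\geq0,\quad\sum_{i=1}^k(p_i+q_i)=n.
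\end{equation}
If $n=\sum_in_iq_i\in\Sigma$, the choice $p_i=(n_i-1)q_i$ shows that $0\in nI$.

Conversely, suppose $n\leq N$ and $0\in nI$. By the choice of $M$, some sum \eqref{zero-sum} vanishes in $\Z$. Its coefficients have absolute value at most $N^2<\lambda$, so they all vanish. Hence $n=\sum_in_iq_i\in\Sigma$.

Let $Y$ be given by Proposition \ref{sums} for $M,N,I$, and put $X=Y\times X_\delta$. Let $L/K$ have degree $n$. If $n\in\Sigma$, then $L\in\CL(Y;K)$ and $X_\delta(L)\neq\emptyset$, so $L\in\CL(X;K)$. If $X(L)\neq\emptyset$, then $\delta\mid n$. This gives $n\in\Sigma$ when $n>N$, and Proposition \ref{sums}(1) gives $n\in\Sigma$ when $n\leq N$.
\end{proof}

\section{Supplementary proofs}\label{supp}

\begin{proof}[Proof of Theorem \ref{classification}]
Put $\delta=\gcd\Sigma$. Suppose $\Sigma$ has the two stated properties, and choose $N$ so that $\Sigma$ contains every multiple of $\delta$ exceeding $N$. Then $\Sigma$ is a finite union of semigroups, namely the set of these multiples and the sets $n\Z_{>0}$ for $n\in\Sigma$ with $n\leq N$. By Theorem \ref{main}, $\Sigma$ is realized by a finite disjoint union $Z$ of nice varieties. Let $V\supset Z$ be given by Proposition \ref{embed} for this $N$. Then $V\times X_\delta$ is nice and realizes $\Sigma$.

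The necessity is well known (cf. \cite{CMP}), and we recall the argument. Suppose a nice variety $V$ realizes $\Sigma$. Points persist in extensions, so $\Sigma$ is closed under taking multiples. The degrees of the closed points of $V$ lie in $\Sigma$ and have greatest common divisor $\delta$. We may assume $\dim V>0$. By the Bertini argument in the proof of Proposition \ref{embed}, $V$ contains a nice curve through finitely many closed points whose degrees have greatest common divisor $\delta$. By Riemann--Roch, every large multiple $n$ of $\delta$ is the degree of a map from this curve to $\PP^1$. Hilbert's irreducibility theorem gives a closed point of degree $n$, so $n\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{persistence}]
By compactness there is a finite subgroup $B\subset\Br_1X$ to which no adelic point is orthogonal. Choose a finite extension $F/K$ such that $B$ maps to zero in $\Br X_F$. By spreading out, there is a finite set $S$ of places of $K$ such that, for $p\notin S$, the set $X(K_p)$ is nonempty and $B$ vanishes on $X(E)$ for every finite extension $E/K_p$.

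Let $m\geq1$. By weak approximation and Krasner's lemma there is a field $L$ of degree $1+m[F:K]$ over $K$ with
\[L\otimes_KK_p\cong(K\times F^m)\otimes_KK_p\qquad\text{for all }p\in S.\]
Here one obtains a field by imposing an Eisenstein condition at a place outside $S$. Let $w_p$ be the place of $L$ given by the first factor, so that $L_{w_p}=K_p$.

Suppose $x\in X(L)$. For $\beta\in B$, the class $\beta(x)$ vanishes at the places not above $S$. It also vanishes at the places above $S$ other than the $w_p$, since their completions contain $F$. Hence $\sum_{p\in S}\inv_{w_p}\beta(x)=0$. The images of $x$ in $X(L_{w_p})$ for $p\in S$, together with arbitrary local points outside $S$, form an adelic point over $K$ orthogonal to $B$. This is a contradiction.
\end{proof}

\appendix
\section{Embeddings with no new points of small degree}

The following lemma adapts a construction of Poonen \cite{Poo10}.

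\begin{lem}\label{curve}
For every $N\geq1$ there is a nice curve $C$ over $K$ with a point $o\in C(K)$ which is its only closed point of degree at most $N$.
\end{lem}
\begin{proof}
Frey \cite{Frey} deduced from Faltings' theorem that a nice curve over $K$ with a $K$-point and with infinitely many closed points of degree at most $N$ has gonality at most $2N$. The Fermat curve $C_0:x^{2N+2}+y^{2N+2}=z^{2N+2}$ has a $K$-point $c_0$. It has gonality $2N+1$, being a smooth plane curve. So it has only finitely many closed points $c_0,\dots,c_m$ of degree at most $N$. Let $c_\infty$ be another closed point.

By the Chinese remainder theorem, there is a monic polynomial $F(T)$ of degree $N+2$ over the semilocal ring of $C_0$ at these points such that
\begin{itemize}
\item its reduction at $c_0$ is $T$ times an irreducible polynomial of degree $N+1$;
\item its reduction at each of $c_1,\dots,c_m$ is irreducible;
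\item it is Eisenstein at $c_\infty$.
\end{itemize}
The last condition makes $F$ irreducible over $\ov K(C_0)$. So $F$ defines a cover $C\to C_0$ by a nice curve. Its fibres over $c_0,\dots,c_m$ are given by the reductions of $F$, since these are separable. A closed point of $C$ of degree at most $N$ lies in one of these fibres, so it is the point $T=0$ over $c_0$.
\end{proof}

\begin{prop}\label{embed}
Let $Z$ be a nonempty smooth projective $K$-scheme and $N\geq1$. Then $Z$ is a closed subscheme of a nice variety $V$ such that $V(L)=Z(L)$ whenever $[L:K]\leq N$.
\end{prop}
\begin{proof}
Embed $Z$ in $\PP^n$, take $(C,o)$ from Lemma \ref{curve}, and put $m=2\dim Z+2$. Let $V_0=\PP^n\times C^m$ and regard $Z$ as a subscheme of $\Pi=\PP^n\times\{(o,\dots,o)\}$. All closed points of $V_0$ of degree at most $N$ lie in $\Pi$. We construct nice varieties $V_0\supset V_1\supset\dots\supset V_{n+1}\supset Z$ with
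\[\dim V_i=n+m-i,\qquad\dim\bigl((V_i\cap\Pi)\setminus Z\bigr)\leq n-i,\]
using the Bertini argument of \cite{KA}.

Suppose $V_i$ is given and $i\leq n$. Then $\dim V_i\geq2$ and $\dim V_i>2\dim Z$. Let $\CI$ be the ideal sheaf of $Z$ in $V_i$, and choose a very ample line bundle $\mathcal M$ such that $\CI\otimes\mathcal M$ is globally generated. Let $V_{i+1}$ be the zero scheme of a general section of $\CI\otimes\mathcal M$, which may be taken over the infinite field $K$.

By Bertini's theorem, $V_{i+1}$ is smooth away from $Z$, and it contains no component of $(V_i\cap\Pi)\setminus Z$. The sections generate the vector bundle $(\CI/\CI^2)\otimes\mathcal M$ on $Z$, whose rank exceeds $\dim Z$. The image of a general section in this bundle therefore vanishes nowhere, so $V_{i+1}$ is smooth along $Z$. As an ample divisor on $V_i$, it is geometrically connected, hence nice.

Finally $V=V_{n+1}$ meets $\Pi$ only in $Z$, and so has the required property.
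\end{proof}

\end{document}
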